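# Free boundary disks in spherical wedges and the uniqueness of the Lawson surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed embedded minimal surface of $\mathbb S^3$ that is cut into disks by $k\ge3$ spheres of symmetry through a common great circle is a Lawson surface $\xi_{m,k-1}$. This classifies the embedded free boundary minimal disks in a wedge of angle $\pi/k$, with any number of corners. It characterizes every Lawson surface of genus at least two by a dihedral group and a topological condition. We also show that Lawson's metric is the only maximizer of the normalized first eigenvalue among the metrics invariant under that group.

## 1. Introduction and statement of the results

### 1.1. Historical introduction

An embedded minimal surface of low genus in $\mathbb S^3$ is determined by its topology. Almgren [Al] proved this for spheres, and Brendle [B] for tori. The free boundary theory follows the same pattern, starting with Nitsche's theorem on disks [N].

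For annuli in geodesic balls of $\mathbb S^3$, Cerezo, Fernández and Mira [CFM] found many non-rotational examples with dihedral reflection symmetry. These include immersed minimal annuli, and embedded annuli of non-zero constant mean curvature. They conjectured that embeddedness and minimality together force rotational symmetry. Parise and Zhu [PZ] have since proved the uniqueness of embedded free boundary minimal annuli in the Euclidean ball and in spherical caps. The Euclidean case was obtained independently by Chodosh and Gianocca [CG]. It is therefore natural to look for uniqueness theorems in negative Euler characteristic.

The model examples there are Lawson's surfaces $\xi_{m,l}\subset\mathbb S^3$, of genus $ml$ [L]. Kapouleas and Wiygul [KW] showed that each is determined by its genus and its full symmetry group. Kusner, Lü and Wang [KLW] replaced that group by certain subgroups of index two. Espinar and Pérez [EP] characterized $\xi_{2,1}$ using a group that contains two orthogonal reflections and a half-turn. In these results the order of the prescribed group is comparable to the genus, so the quotient surface has bounded complexity.

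### 1.2. Main results

Here we prescribe a group that does not grow with the genus. A *mirror* of a surface is a great sphere whose reflection preserves it. Fix $k\ge3$, write $\mathbb S^3=\{(x,y)\in\mathbb C^2:|x|^2+|y|^2=1\}$, and put
$$\alpha=\pi/k,\qquad \mathcal K=\{re^{i\omega}:r\ge0,\ 0\le\omega\le\alpha\},\qquad W=\{(x,y)\in\mathbb S^3:y\in\mathcal K\}.$$
Let $G$ be the dihedral group of order $2k$ generated by the reflections in the two faces of the wedge $W$. A closed embedded $G$-invariant minimal surface $\Sigma$ meets the faces orthogonally. So $\Sigma\cap W$ has free boundary in $W$, with corners on the edge $\{y=0\}$.

**Theorem 1.1.** *Let $\Sigma\subset\mathbb S^3$ be a closed embedded $G$-invariant minimal surface of positive genus. If $\Sigma\cap W$ is a disk, with $2m+2$ corners, then $\Sigma$ is congruent to $\xi_{m,k-1}$.*

No relation between the corners is assumed, and a disk with $2m+2$ corners has $2m-1$ conformal moduli. The rotational symmetry of order $m+1$ along the edge is part of the conclusion. Since $\xi_{m,l}$ and $\xi_{l,m}$ are congruent, the theorem covers every Lawson surface of genus at least two.

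When there are many mirrors, the topological hypothesis is automatic.

**Corollary 1.2.** *A closed embedded minimal surface of genus $g\ge2$ in $\mathbb S^3$ with more than $g$ mirrors through a common great circle is congruent to $\xi_{g,1}$.*

The proof also solves, for these actions, the equivariant eigenvalue problem studied in [KKMS, V].

**Theorem 1.3.** *For $m\ge1$, every $G$-invariant Riemannian metric $h$ on the surface $\xi_{m,k-1}$ satisfies*
$$\lambda_1(h)\operatorname{Area}(h)\le2\operatorname{Area}(\xi_{m,k-1}).$$
*Equality holds if and only if $h$ is, up to scale and isometry, the induced metric.*

### 1.3. Organization of the paper and sketch of the proof

In Section 2 we associate a normalized first eigenvalue $\bar\lambda$ to a conformal polygon with a density. In Section 3 we show that an embedded disk is parametrized by first eigenfunctions. This follows the approach to uniqueness of Montiel–Ros [MR] and Fraser–Schoen [FS]. As in Choe–Soret [CS], embeddedness enters through Ros's two-piece property [R].

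Section 4 contains the main idea. On any such disk with $2b$ corners, we use the Gauss map to construct $2b-1$ independent variations that decrease area. We use a stream function, a device that Parise and Zhu [PZ] applied to the position vector of an annulus to bound an index from above. Here it is applied to a branched map, and it gives a bound from below.

In Section 5, two of these variations are used for Hersch's balancing argument [Her], and the other $2b-3$ move the conformal structure in every direction. It follows that *each* disk is a strict local maximum of $\bar\lambda$. The comparison between area and energy in this step is that of Ejiri–Micallef [EM].

Two different local maxima would produce a mountain pass. In Sections 6 and 7 we show that this mountain pass would be another disk of the same kind, which leads to a contradiction. We use a regularization of Ginzburg–Landau type, as in Karpukhin–Stern [KS]. The fact that corners cannot collide is proved in Appendix A. Combining local rigidity with compactness on a space of conformal polygons is in the spirit of the work of Meeks–Wolf on Scherk's surface [MW].

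### 1.4. Open problems

We only treat the acute angles $\pi/k$, and it is natural to ask for the same theorem in any convex wedge. Section 4 uses minimality and the fact that the faces are totally geodesic. It therefore says nothing about non-zero constant mean curvature. It also leaves open whether the Euclidean ball contains a unique embedded free boundary minimal surface of genus zero with three boundary components.

## 2. Preliminaries

### 2.1. Polygons

Let $\mathbb D$ be the unit disk. A *polygon* is a tuple $t=(t_1,\dots,t_{2b})$ of distinct points of $\partial\mathbb D$ in counterclockwise order, called *corners*. The open arcs $(t_j,t_{j+1})$ with $j$ odd form a set $A$, and the others form a set $B$.

Gluing $2k$ copies of $\mathbb D$ by reflection along $A$ and $B$ gives a closed Riemann surface $M_t$ of genus $(b-1)(k-1)$, on which $G$ acts. At a corner there is a conformal or anticonformal coordinate $w$ of $M_t$ in which $\mathbb D=\{0<\arg w<\alpha\}$ and $A=\{\arg w=0\}$. Note that $|w|\sim|z-t_j|^{1/k}$.

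Let
$$\mathcal H_t=\{y\in H^1(\mathbb D,\mathbb C):\ y\in\mathbb R\text{ on }A,\ y\in e^{i\alpha}\mathbb R\text{ on }B\}.$$
An $H^1$ map $X=(x,y)$, with $x$ valued in a Euclidean space, is *admissible* if $y\in\mathcal H_t$. It then extends to $M_t$, with $x$ invariant and $y$ equivariant. Differential equations for $X$ are always meant on $M_t$; this includes the natural boundary conditions. Integrals are over $\mathbb D$ unless stated otherwise, and $E(X)=\int|\nabla X|^2$.

If $\Sigma$ is a closed embedded $G$-invariant minimal surface, then $\Sigma\cap W\cong\Sigma/G$ is connected and has an even number $q$ of corners. The Riemann–Hurwitz formula gives
$$\chi(\Sigma)=2k\,\chi(\Sigma\cap W)-(k-1)q.\tag{2.1}$$
When $\Sigma\cap W$ is a disk, $\Sigma$ is conformally some $M_t$. The surface $\xi_{b-1,k-1}$, suitably placed, is $G$-invariant with $q=2b$ [L, KW]. By (2.1), it meets $W$ in a disk.

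### 2.2. Eigenvalues

A *density* is a function $V\ge0$, $V\not\equiv0$, that lies in $L^p(\mathbb D)$ for some $p>1$. It transforms as an area form. Define
$$\mu=\inf_{\int Vu=0}\frac{\int|\nabla u|^2}{\int Vu^2},\qquad \nu=\inf_{y\in\mathcal H_t}\frac{\int|\nabla y|^2}{\int V|y|^2},\qquad \lambda(t,V)=\min(\mu,\nu),\qquad\bar\lambda=\lambda\int V.$$
These numbers are Möbius invariant, and $\bar\lambda\le8\pi$ by [Her]. A Möbius transformation of $\mathbb D$ can always be chosen so that $\int zV=0$.

**Lemma 2.1.**

1. *Let $y\not\equiv0$ be a $\mathcal K$-valued solution of $\Delta y+Vy=0$, with $V\geq0$. Then $y\ne0$ away from the corners, and $0<\arg y<\alpha$ in $\mathbb D$.*
2. *If moreover $V$ is smooth on $M_t$, then $y=aw+O(|w|^2)$ with $a>0$ at each corner. Hence, for each $p\in\partial\mathbb D$, the mean of $|y|^2$ over $B_\rho(p)\cap\mathbb D$ is at least $c\rho^{2/k}$ for small $\rho$.*
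3. *The minimizers for $\nu$ are the real multiples of one $\mathcal K$-valued map.*

*Proof.* (1) The function $\operatorname{Re}y$ is non-negative, superharmonic and even across $A$. It is not identically zero, since $\alpha<\pi/2$. So it is positive on $\mathbb D\cup A$. Likewise $\operatorname{Re}(e^{-i\alpha}y)>0$ on $\mathbb D\cup B$. The non-negative superharmonic functions $\operatorname{Im}y$ and $\operatorname{Im}(e^{i\alpha}\bar y)$ are then positive on $B$ and $A$ respectively, hence in $\mathbb D$.

(2) Equivariance gives the expansion, with $a$ real. The Fourier coefficient $c(r)=\int_0^\alpha\operatorname{Re}(y(re^{i\omega})e^{-i\omega})\,d\omega$ is positive and satisfies $c''+c'/r-c/r^2\le0$. So $c/r$ is non-increasing, and $a\alpha=\lim_{r\to0}c/r>0$.

(3) Replace a minimizer $y$ by $|y|\exp(i\min(\alpha,\vartheta))$, where $\vartheta\in[0,\pi/2]$ is the angle between $y$ and the real axis. This operation is $1$-Lipschitz, and preserves $|y|$ and $\mathcal H_t$. It thus produces a $\mathcal K$-valued minimizer. By (1), $\operatorname{Im}y$ has no zeros in $\mathbb D$. As this holds for every non-zero minimizer, the minimizers form a line. ∎

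The proof of (2) also applies on a half-plane with finitely many corners, or none.

**Lemma 2.2.** *Let $V$ be bounded on $M_t$, with $\nu\ge1$. Let $\mathcal E$ be a space of invariant solutions of $\Delta u+Vu=0$ whose non-zero elements have exactly two nodal domains in $\mathbb D$. Then each of these has exactly two zeros on $\partial\mathbb D$, and $\dim\mathcal E\le2$.*

*If $u_1,u_2$ is a basis of $\mathcal E$, then $x=u_1+iu_2$ does not vanish on $\partial\mathbb D$, and $\arg x:\partial\mathbb D\to\mathbb R/2\pi\mathbb Z$ is a homeomorphism with non-zero derivative away from the corners.*

*Proof.* By Lemma 2.1, the first Dirichlet eigenvalue of $V$ is larger than $\nu\ge1$. So every nodal domain of $u\in\mathcal E$ reaches a boundary point where $u\neq0$.

At a boundary zero, the leading term of $u$ is an invariant harmonic polynomial [HW]. It is $c\operatorname{Re}z^j$ in a half-plane coordinate $z$, also at a corner. Suppose $j\ge2$. Then the first and third of three consecutive nodal sectors lie in the same nodal domain. A loop through them cuts the second one off from $\partial\mathbb D$, which is impossible.

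So $u$ changes sign at each boundary zero. Four such zeros would give three nodal domains, so there are exactly two. At any boundary point, the value of $u$ and the coefficient of $\operatorname{Re}z$ cannot both vanish. This gives $\dim\mathcal E\le2$, $x\ne0$, and the assertion on the derivative. Finally, $\arg x$ has no local extremum and takes each value modulo $\pi$ twice. ∎

For $a$ in the open unit disk of the $x$-plane, let $T_a$ be the conformal dilation of $\mathbb S^3$ along $a$ that multiplies the metric by $(1-|a|^2)/(1-\langle a,\cdot\rangle)^2$. It commutes with $G$.

Let $Y:\mathbb D\to\mathbb S^3$ be admissible, with fibers of measure zero. The $V$-mean of the $x$-part of $T_aY$ tends to $-a$ as $|a|\to1$, so it vanishes for some $a$. For this $a$ we obtain Hersch's inequality
$$\bar\lambda(t,V)\le E(T_aY),\tag{2.2}$$
with equality only if $\Delta(T_aY)+\lambda V\,T_aY=0$.

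## 3. Embedded disks and first eigenfunctions

**Definition 3.1.** An *extremal disk* is an admissible map $X=(x,y):\mathbb D\to W$ that extends to a smooth, non-constant, weakly conformal harmonic map $M_t\to\mathbb S^3$, and satisfies $\lambda(t,|\nabla X|^2)=1$.

**Proposition 3.2.** *If $\Sigma$ is as in Theorem 1.1, a conformal parametrization $X$ of $\Sigma\cap W$ is an extremal disk.*

*Proof.* Let $V=|\nabla X|^2$, so that $\Delta X+VX=0$. The eigenfunction $y$ is not orthogonal to the $\mathcal K$-valued minimizer of Lemma 2.1. Hence $\nu=1$, and it remains to show that $\mu\ge1$.

By Ros [R], every great sphere divides $\Sigma$ into exactly two components. Passing to $\Sigma/G$, each function $\langle a,x\rangle$ with $a\ne0$ has two nodal domains in $\mathbb D$. By Lemma 2.2, $\theta=\arg x$ parametrizes $\partial\mathbb D$.

Solve $\Delta\zeta+V\zeta=0$ in $\mathbb D$ with $\zeta=|x|$ on $\partial\mathbb D$. This is possible, and the maximum principle holds, because the first Dirichlet eigenvalue exceeds $1$. Odd reflection of $\zeta-|x|$ shows that $\zeta$ is $C^1$ up to the boundary in the coordinates of $M_t$.

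We have $\zeta>0$, and $\zeta\ge\langle a,x\rangle$ for all unit $a$. At each boundary point, equality holds for $a=x/|x|$. Since $x$ has zero normal derivative, Hopf's lemma gives $\varrho:=-\zeta\,\partial_{\mathbf n}\zeta>0$ on $A\cup B$. For $u=\zeta h$,
$$\int|\nabla u|^2-Vu^2=\int\zeta^2|\nabla h|^2-\int_{\partial\mathbb D}\varrho h^2.\tag{3.1}$$

Consider the Steklov problem $\operatorname{div}(\zeta^2\nabla h)=0$, $\zeta^2\partial_{\mathbf n}h=\sigma\varrho h$. The constants solve it with $\sigma=0$. The components of $x/\zeta$ solve it with $\sigma=1$, and their boundary values are $\cos\theta$ and $\sin\theta$.

If $\mu<1$, then by (3.1) the first positive eigenvalue is less than $1$. Its eigenfunction $h$ is then $\varrho$-orthogonal to $1,\cos\theta,\sin\theta$. By Courant's theorem $h$ has two nodal domains, so it changes sign only twice on $\partial\mathbb D$. Some combination of $1,\cos\theta,\sin\theta$ has the same signs, a contradiction. ∎

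## 4. The Gauss map of an extremal disk

From now on we fix $b\ge2$. Let $X$ be an extremal disk with $2b$ corners. Its unit normal $N$ extends across possible branch points. We denote by $Z\in\mathbb C$ the $x$-part of $N$.

### 4.1. The zeros of $Z$

**Proposition 4.1.** *$X$ is an immersion of $M_t$, and $Z\ne0$ on $\partial\mathbb D$. After replacing $Z$ by $\bar Z$ if necessary, at each zero $p_i$ we have*
$$Z=L_i(z^{d_i})+O(|z|^{d_i+1}),$$
*where $z$ is centered at $p_i$, $L_i$ is real linear, $\det L_i>0$, and $\sum d_i=b-1$.*

*Proof.* We have $y\not\equiv0$, since a weakly conformal map into a circle is constant. By Lemma 2.1 and Hopf's lemma, $X$ is an immersion along $\partial\mathbb D$.

Suppose that $x$ takes values in a line. Then each boundary arc runs along a half great circle from one point of the edge to its antipode. So $x$ has $2b\ge4$ boundary zeros, contrary to Courant's theorem and Lemma 2.2. Hence the components of $x$ are independent. By Lemma 2.2 we may assume that $x\wedge x'>0$ on the arcs, and that $x$ has degree one on $\partial\mathbb D$.

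Parametrize a boundary arc by arclength as a curve $\gamma=(x,|y|)$ in $\mathbb S^2$. Then $N=\pm\gamma\times\gamma'$, which gives
$$\bar xZ=\mp\big(|y|\,x\wedge x'+i|y|'\big).$$
The expression in parentheses goes from $i$ to $-i$ through the right half-plane. So $Z\neq0$ on the boundary, and $\arg(\bar xZ)$ decreases by $\pi$ along each of the $2b$ arcs. Therefore
$$\deg Z|_{\partial\mathbb D}=1-b.\tag{4.1}$$

Now consider $\omega=\arg y$, which solves $\operatorname{div}(|y|^2\nabla\omega)=0$. The form $d\omega$ has no zeros on the arcs, by Hopf's lemma. On $M_t$ it has a singularity of index $1$ at each corner. Let $j_p\geq0$ be its order of vanishing at $p\in\mathbb D$. The Poincaré–Hopf theorem gives $2b-2k\sum j_p=\chi(M_t)$, that is,
$$\sum j_p=b-1.\tag{4.2}$$

Let $m_p\le j_p$ be the branching order of $X$ at $p$. Thus $X_z=z^{m_p}(e+O(|z|))$, where the real and imaginary parts of $e$ span the tangent plane $T_p$.

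Suppose that $Z(p)=0$. Then $N(p)=\pm(0,iy/|y|)$, so $h=\langle N(p),X\rangle=\pm|y|\sin(\omega-\omega(p))$ vanishes to order $j_p+1$. The identities $\langle N-N(p),X_z\rangle=-h_z$ and $\langle N-N(p),X\rangle=-h$ show that $j_p>m_p$ and that
$$N-N(p)=\operatorname{Re}(c\,z^{j_p-m_p}\bar e)+O(|z|^{j_p-m_p+1}),\qquad c\ne0.$$
The projection of $T_p$ to the $x$-plane is injective: if $(0,v)\in T_p$, then $v$ is orthogonal to both $y$ and $iy$. So $Z$ has local degree $\pm(j_p-m_p)$ at $p$.

Comparing (4.1) with (4.2), all $m_p$ vanish and all local degrees have the same sign. ∎

### 4.2. Variations that decrease area

In this subsection we use the induced metric. The second variation of area is
$$Q(\phi)=\int|\nabla\phi|^2-(|II|^2+2)\phi^2 .$$

**Theorem 4.2.** *There is a subspace of $H^1(\mathbb D)$ of dimension $2b-1$, containing the two components of $Z$, on which $Q$ is negative definite.*

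*Proof.* The map $Z=re^{i\vartheta}$ is $G$-invariant and solves $\Delta Z+|II|^2Z=0$. Thus
$$\operatorname{div}(r^2\nabla\vartheta)=0,\qquad\Delta r=r(|\nabla\vartheta|^2-|II|^2).\tag{4.3}$$
The form $r^2{*d\vartheta}$ is smooth and closed, and it vanishes along $\partial\mathbb D$. Write it as $d\psi$, with $\psi=0$ on $\partial\mathbb D$.

By Proposition 4.1, $\psi=\psi(p_i)-c_i|z|^{2d_i}+\cdots$ near $p_i$, with $c_i>0$. Elsewhere $\operatorname{div}(r^{-2}\nabla\psi)=0$. So $\psi$ has no interior minimum, and $\psi>0$ in $\mathbb D$.

There are no critical points of $\psi$ in $\mathbb D$ close to the boundary. This follows from Hopf's lemma on the arcs, and from the leading term $c\operatorname{Im}w^k$ at the corners. The critical points other than the zeros $p_1,\dots,p_l$ are therefore finitely many saddles $s$. By Poincaré–Hopf, their multiplicities satisfy
$$\sum m_s=l-1.\tag{4.4}$$

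The gradient lines of $\psi$ are the level lines of $\vartheta$. Those that end at $p_i$ are parametrized by a lift of $\vartheta$ to the circle $C_i=\mathbb R/2\pi d_i\mathbb Z$. All but finitely many of them come from $\partial\mathbb D$. On each $C_i$ choose a function
$$F_i\in\operatorname{span}\{\cos(j\vartheta/d_i),\ \sin(j\vartheta/d_i):0\le j\le d_i\}.$$
Let $F$ take the value $F_i(\vartheta)$ on the corresponding gradient line.

We extend $F$ by treating the saddles in order of decreasing $\psi$. Each of the $m_s+1$ lines that ascend from $s$ ends at a zero or at a higher saddle, so it already carries a value. We require these values to agree, which is $m_s$ linear conditions on $(F_1,\dots,F_l)$. We then give the common value to $s$ and to the lines that descend from it.

Near $s$, the level set $\{\vartheta=\vartheta(s)\}$ consists of $2m_s+2$ rays, alternately ascending and descending. On each sector between them, $F$ is a Lipschitz function of $\vartheta$, inherited from a neighbourhood of the adjacent ascending ray. These functions agree on the rays. Hence $F$ is continuous away from the $p_i$, with $|\nabla F|\le C|\nabla\vartheta|$, and $\phi=rF$ belongs to $H^1$.

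By (4.4), the functions $\phi$ so obtained form a space of dimension at least
$$\sum(2d_i+1)-(l-1)=2b-1.$$
It contains $r\cos\vartheta$ and $r\sin\vartheta$. We integrate by parts using (4.3) and $\partial_{\mathbf n}r=0$, and note that $r^2|\nabla\vartheta|^2dA=d\vartheta\wedge d\psi$. This gives
$$\int|\nabla\phi|^2-|II|^2\phi^2=\int r^2\big(|\nabla F|^2-|\nabla\vartheta|^2F^2\big)=\sum_i\psi(p_i)\int_{C_i}(F_i'^2-F_i^2)\le0.$$
So $Q(\phi)\le-2\int\phi^2$. ∎

## 5. Extremal disks are strict local maxima

Let $\mathcal T$ be the space of polygons with $2b$ labelled corners, modulo Möbius transformations. Fixing $t_1,t_2,t_3$ shows that it is a manifold of dimension $2b-3$.

**Proposition 5.1.** *Let $X$ be an extremal disk on the polygon $t$.*

1. *Every density satisfies $\bar\lambda(t,V)\le E(X)$, with equality only if $V$ is a multiple of $|\nabla X|^2$.*
2. *There are arbitrarily small compact neighbourhoods $\mathcal N$ of $[t]$ in $\mathcal T$ such that $\sup\{\bar\lambda(t',V):[t']\in\partial\mathcal N,\ V\text{ a density}\}<E(X)$.*

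*Proof.* Let $Y:M_t\to\mathbb S^3$ be an equivariant immersion with normal $N$ and $\Delta Y=2HN-2Y$. Put $f=1-\langle a,Y\rangle$. Integrating $\Delta\log f$ gives
$$\operatorname{Area}(T_aY)=\int\frac{1-|a|^2}{f^2}=\int1+\frac{2H\langle a,N\rangle}f-\frac{\langle a,N\rangle^2}{f^2}.\tag{5.1}$$
For $Y=X$ we have $H=0$, and $\langle a,Z\rangle\not\equiv0$ when $a\ne0$, by (4.1). Together with (2.2), this proves (1).

For (2), take a complement $\mathcal W$ of the components of $Z$ in the space of Theorem 4.2. After a small perturbation in $H^1$, we may assume that its elements are smooth and invariant on $M_t$, and vanish near the corners. For small $\phi\in\mathcal W$, set
$$Y_\phi=X\cos\phi+N\sin\phi,\qquad\mathcal A(a,\phi)=\operatorname{Area}(T_aY_\phi).$$

The function $\mathcal A$ has a critical point at $(0,0)$. Its Hessian there is $Q(\phi-\langle a,Z\rangle)$, which is negative definite. So $\mathcal A\le\mathcal A(0,0)-c|\phi|^2$ when $|a|,|\phi|\le r_0$, for some $r_0>0$.

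By (5.1), we also have $\mathcal A\le\int1+2H^2-\langle a,N\rangle^2/8$. For $|a|\ge r_0$ and $\phi$ small, this is at most $\mathcal A(0,0)-cr_0^2$. Hence, for small $\phi$,
$$\sup_a2\mathcal A(a,\phi)\le E(X)-c|\phi|^2.\tag{5.2}$$

The metric induced by $Y_\phi$ has Beltrami coefficient $\dot\mu(\phi)+O(|\phi|^2)$, where $\dot\mu(\phi)$ is smooth on $\overline{\mathbb D}$ and linear in $\phi$. Let $v_\phi$ be the smooth vector field that is tangent to $\partial\mathbb D$, vanishes at $t_1,t_2,t_3$, and solves $\partial_{\bar z}v_\phi=\dot\mu(\phi)$. Let $h_\phi$ be its flow at time one.

The map $Y_\phi\circ h_\phi^{-1}$ is admissible for $h_\phi(t)$, and has Beltrami coefficient $O(|\phi|^2)$. So the energy of its composition with $T_a$ is at most $2\mathcal A(a,\phi)(1+C|\phi|^4)$. By (2.2) and (5.2),
$$\bar\lambda(h_\phi(t),V)\le E(X)-c'|\phi|^2\qquad\text{for all }V.\tag{5.3}$$

Suppose that $v_\phi$ vanishes at all the corners for some small $\phi\neq0$. Then $h_\phi(t)=t$, and (5.3) fails for $V=|\nabla X|^2$. So the differential of $\phi\mapsto[h_\phi(t)]$ at $0$ is injective. Since $\dim\mathcal W=2b-3$, this map is a local diffeomorphism. We take for $\mathcal N$ the image of a small ball. ∎

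## 6. The mountain pass

We shall find critical points of a regularized problem, in which the arcs have length at least $\delta$. They satisfy the following conditions, where $\mathfrak h=\langle X_z,X_z\rangle$ is the Hopf differential.

**Definition 6.1.** Let $\delta>0$ and $\varepsilon\ge0$. A triple $(t,U,X)$ is *$(\delta,\varepsilon)$-critical* if:

1. all arcs of $t$ have length at least $\delta$, and $U$ is a density with $\lambda(t,U)=1$ and $\int zU=0$;
2. $X:\mathbb D\to\mathbb C\times\mathcal K$ is an admissible solution of $\Delta X+UX=0$;
3. for some $f=1+\langle\ell,z\rangle$, with $\ell\in\mathbb C$,
$$|X|^2\ge f-2\varepsilon U,\qquad\text{with equality where }U>0;\tag{6.1}$$
4. there are $s_j\ge0$, equal to zero unless $(t_j,t_{j+1})$ has length $\delta$, such that
$$-8\operatorname{Re}\int\mathfrak h\,v_{\bar z}+\varepsilon\int U^2\operatorname{div}v+\int U\langle\ell,v\rangle+\sum_js_j(v_{j+1}-v_j)=0\tag{6.2}$$
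for every smooth vector field $v$ tangent to $\partial\mathbb D$. Here $v_j$ is the angular velocity of $v$ at $t_j$.

When $\varepsilon=0$, the terms containing $\varepsilon$ are omitted. After a Möbius transformation, an extremal disk is $(\delta,0)$-critical for small $\delta$, with $U=|\nabla X|^2$, $\ell=0$ and $s_j=0$.

Describe polygons by the angles $\theta_j\in\mathbb R$ of their corners, with $\theta_{2b+1}=\theta_1+2\pi$. Consider the closed convex set
$$\mathcal C_\delta=\Big\{(t,V)\in\mathbb R^{2b}\times L^2(\mathbb D):\ \theta_{j+1}-\theta_j\ge\delta,\ V\ge0,\ \int V=1,\ \int zV=0\Big\},$$
and the functional
$$I_\varepsilon(t,V)=\kappa(t,V)+\varepsilon\int V^2,\qquad\kappa=1/\lambda.$$

**Proposition 6.2.** *Let $\varepsilon>0$ and $P_0,P_1\in\mathcal C_\delta$. Let $c$ be the infimum of $\max I_\varepsilon$ over the paths in $\mathcal C_\delta$ from $P_0$ to $P_1$. Assume that $c>\max(I_\varepsilon(P_0),I_\varepsilon(P_1))$. Then, for some $\varepsilon'\in(0,\varepsilon]$, there is a $(\delta,\varepsilon')$-critical triple with*
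$$0\le c-\frac1{\int U}\le2c^2\varepsilon'\int U^2.\tag{6.3}$$

*Proof.* The number $\kappa$ is the supremum of the quotients
$$\frac{\int Vu^2-(\int Vu)^2}{\int|\nabla u|^2},\qquad\frac{\int V|y|^2}{\int|\nabla y|^2}\quad(y\in\mathcal H_t).$$
Locally we identify the spaces $\mathcal H_t$ by a smooth family of diffeomorphisms. When $V$ is bounded in $L^2$, the normalized eigenfunctions are bounded in $W^{2,2}(M_t)$. They therefore lie in a compact subset of $H^1\cap C^0$. On that set the quotients are $C^1$ in $(t,V)$, with derivatives that are continuous in all variables.

Thus $\kappa$ is locally Lipschitz, and its generalized gradient is the convex hull of the gradients of the maximizing quotients [Cl, §2.8]. An element of it is given by a map $\Phi=(u_1,\dots,u_n,y)$ of eigenfunctions, with $E(\Phi)=1$ and $y$ valued in $\mathcal K$. Its $V$-component is $|\Phi|^2$.

We use the mountain pass theorem for locally Lipschitz functions on closed convex sets [MP, Ch. 3]. It gives points $P^{(i)}$ with $I_\varepsilon(P^{(i)})\to c$, and generalized gradients $g_i$ of $I_\varepsilon$ at them, such that
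$$\langle g_i,P-P^{(i)}\rangle\ge-o(1)\|P-P^{(i)}\|\qquad\text{for all }P\in\mathcal C_\delta.$$
Along a subsequence, the angles converge modulo $2\pi$, $V_i\rightharpoonup V$, and $|\Phi_i|^2$ converges uniformly. Testing with $V$ gives $\int V_i(V-V_i)\ge-o(1)$, so $V_i\to V$ strongly. We obtain a critical point $(t,V)$ at level $c$, with an associated map $\Phi$.

Criticality in $V$ means that $|\Phi|^2+2\varepsilon V$ is bounded below by an affine function, with equality where $V>0$. Integrating against $V$ shows that the constant term of this function is $c_0=\kappa+2\varepsilon\int V^2\in[\kappa,2c]$. Set
$$X=\Phi/\sqrt{c_0},\qquad U=V/\kappa,\qquad\varepsilon'=\varepsilon\kappa/c_0.$$
Then (6.1) and (6.3) hold. Moreover $U=(f-|X|^2)_+/2\varepsilon'$ is bounded and lies in $H^1$. By Lemma 2.2 the $u_i$ span at most two dimensions, so after a rotation $x$ takes values in $\mathbb C$.

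Let $h_s$ be the flow of $v$. A direct computation gives
$$\frac d{ds}\Big|_{s=0}\int|\nabla(X\circ h_s^{-1})|^2-U|X\circ h_s^{-1}|^2=-8\operatorname{Re}\int\mathfrak h\,v_{\bar z}+\int U\langle v,\nabla|X|^2\rangle.$$
By (6.1), the last integral equals $\int U\langle\ell,v\rangle+\varepsilon'\int U^2\operatorname{div}v$.

On the left, the $x$-part contributes zero, since it consists of Neumann eigenfunctions. The $y$-part contributes zero when all $v_j$ vanish, so its contribution depends only on the $v_j$. This contribution is $-1/(\kappa c_0)$ times the $t$-component of the generalized gradient, applied to $(v_j)$. By criticality in $t$, that component is a non-negative combination of the differentials of the active constraints $\theta_{j+1}-\theta_j\ge\delta$. This is (6.2). ∎

**Proposition 6.3.** *Let $(t_n,U_n,X_n)$ be $(\delta_n,\varepsilon_n)$-critical triples with $2b$ corners. Assume that $\delta_n\to0$, $\varepsilon_n/\delta_n^2\to0$ and $\int U_n\to\Lambda>0$. Then, along a subsequence, $\varepsilon_n\int U_n^2\to0$. Moreover, there is an extremal disk with $2b$ corners and energy $\Lambda$.*

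*Proof.* See Appendix A. ∎

## 7. Uniqueness of the Lawson surfaces

### 7.1. The maximum of $\bar\lambda$

Extremal disks with $2b$ corners exist, by Proposition 3.2 applied to $\xi_{b-1,k-1}$. Their energies are bounded away from zero, because a closed minimal surface of $\mathbb S^3$ has area at least $4\pi$. Applying Proposition 6.3 with $\varepsilon_n=0$, we find one of *least* energy. We call it $X_0$, its polygon $t^0$, and its energy $E_0$.

**Theorem 7.1.** *If $\bar\lambda(t,V)\ge E_0$, then up to a Möbius transformation $t=t^0$ and $V$ is a multiple of $|\nabla X_0|^2$.*

*Proof.* Suppose that $[t]\neq[t^0]$. By Proposition 5.1, there are a compact neighbourhood $\mathcal N$ of $[t^0]$, not containing $[t]$, and $\eta>0$, such that $1/\bar\lambda\ge1/E_0+2\eta$ over $\partial\mathcal N$.

Truncating a density does not decrease $\lambda$. So we can truncate $|\nabla X_0|^2$ and $V$, and then normalize them. For small $\delta$, this gives points $P_0,P_1\in\mathcal C_\delta$ lying over $[t^0]$ and $[t]$, with $\kappa<1/E_0+\eta$.

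Every path from $P_0$ to $P_1$ passes over $\partial\mathcal N$. Take $\delta_n\to0$ and $\varepsilon_n=\delta_n^3$. For large $n$, Proposition 6.2 applies, with levels $c_n\ge1/E_0+2\eta$. The segment $[P_0,P_1]$ shows that these levels are bounded above.

By (6.3) and Proposition 6.3, there is an extremal disk with $2b$ corners and energy $\lim1/c_n<E_0$. This contradicts the choice of $X_0$. So $[t]=[t^0]$, and Proposition 5.1(1) completes the proof. ∎

### 7.2. Proof of Theorem 1.1

Let $b=m+1$, which is at least $2$ by (2.1). By Proposition 3.2, both $\Sigma$ and $\xi_{m,k-1}$ give extremal disks. So it suffices to show that any extremal disk $X=(x,y)$ is congruent to $X_0=(x_0,y_0)$.

Since $E(X)\ge E_0$, Theorem 7.1 lets us assume that $t=t^0$ and $|\nabla X|^2=|\nabla X_0|^2$. By Lemmas 2.1 and 2.2, $y=cy_0$ and $x=Lx_0$, with $c>0$ and $L$ linear. At a corner $dx=dx_0=0$, so $c=1$. Then $|Lx_0|=|x_0|$. Since $x_0$ takes every direction, $L\in O(2)$. ∎

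### 7.3. Proof of Corollary 1.2

The symmetry group of the surface is finite. So the given reflections generate a dihedral group with $k>g$ mirrors. By (2.1),
$$2g-2=(k-1)q-2k\,\chi(\Sigma\cap W).$$
If $\chi(\Sigma\cap W)<0$, then $g>k$, which is false. If $\chi(\Sigma\cap W)=0$, then $q<2$, so $q=0$ and $g=1$, which is also false.

Hence $\Sigma\cap W$ is a disk, and $\Sigma$ is congruent to $\xi_{m,k-1}$ with $m(k-1)=g<k$. Thus $m=1$ and $k-1=g$. ∎

### 7.4. Proof of Theorem 1.3

An invariant metric $h$ defines a polygon $t$ with $2m+2$ corners and a density $V$. We have $\lambda_1(h)\le\lambda(t,V)$ and $\operatorname{Area}(h)=2k\int V$. By Theorem 7.1 and Section 7.2,
$$\lambda_1(h)\operatorname{Area}(h)\le2kE_0=2\operatorname{Area}(\xi_{m,k-1}),$$
and equality forces $h$ to be Lawson's metric. That metric does give equality, since its first eigenvalue is $2$ by [CS]. ∎

## Appendix A. Proof of Proposition 6.3

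We pass to subsequences freely. The idea behind (A.2) below is to use local stability to obtain strong convergence. It is taken from the literature on eigenvalue optimization; see [V], where Stern is credited.

### A.1. Corners repel each other

**Lemma A.1.** *Consider the upper half-plane with finitely many corners $t_j$, at least two. Let $y\not\equiv0$ be a $\mathcal K$-valued harmonic map, locally in $H^1$, that satisfies the boundary conditions and $|y|=O(|z|^{3/4})$ at infinity. Then*
$$y_z\,\bar y_z=\sum_j\frac{r_j}{z-t_j},\qquad r_j\in\mathbb R,$$
*where $\bar y_z=\partial_z\bar y$. If $\sum r_j=0$, then $\sum r_jt_j>0$.*

*Proof.* Let $e_j=1$ if the arc to the right of $t_j$ lies in $A$, and $e_j=-1$ otherwise. Put $R=\pm\prod(z-t_j)^{e_j}$, with $\arg R=0$ on $A$ and $\arg R=\pi$ on $B$. By the boundary conditions, the holomorphic functions
$$u_+=R^{-1/k}y_z,\qquad u_-=R^{1/k}\bar y_z$$
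are real on $A\cup B$.

At a corner, $y$ is a series in $w^{1+jk}$ and $\bar w^{k-1+jk}$, $j\geq0$, with real coefficients. The coefficient of $w$ is positive, by Lemma 2.1. Here $w=(z-t_j)^{1/k}$ if $e_j=1$, and $w=(t_j-\bar z)^{1/k}$ if $e_j=-1$. So $u_\pm$ has a simple pole with positive residue at each corner with $e_j=\pm1$, and is regular at the others.

At infinity, $|\nabla y|=O(|z|^{-1/4})$ and $|R|\sim|z|^e$ with $e\in\{-1,0,1\}$. Hence
$$u_\pm=q_\pm+\sum_{e_j=\pm1}\frac{c_j}{z-t_j},\qquad c_j>0,$$
where the $q_\pm$ are constants and at least one of them is zero. Both sums are non-empty.

This gives the formula for $y_z\bar y_z=u_+u_-$. If $\sum r_j=0$, then $q_+=q_-=0$. In that case $\sum r_jt_j=\lim_{z\to\infty}z^2u_+u_->0$. ∎

### A.2. Strong convergence

Let $\mathfrak m$ be the weak limit of $U_n$. It has mass $\Lambda$ and barycenter $0$. It is not a Dirac mass: such a mass would lie at $0$, and a logarithmic cutoff would then contradict $\nu\ge1$.

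So, for each $p\in\overline{\mathbb D}$, there is a function $u$ that vanishes near $p$ and satisfies $\int|\nabla u|^2<\int u^2d\mathfrak m$. Since $\mu\ge1$, the form $\int|\nabla\phi|^2-U_n\phi^2$ has index at most one. Therefore, for large $n$,
$$\int U_n\phi^2\le\int|\nabla\phi|^2\qquad\text{for all }\phi\text{ supported in a fixed neighbourhood of }p.\tag{A.1}$$
In particular, $\mathfrak m$ has no atoms, and $\int U_n\phi^2\le C\|\phi\|_{H^1}^2$ for all $\phi$.

By (6.1),
$$E(X_n)+2\varepsilon_n\int U_n^2=\int U_n(|X_n|^2+2\varepsilon_nU_n)=\int U_n.$$
The preceding estimate, applied to $X_n$ minus its mean, then shows that $X_n$ is bounded in $H^1$. By (6.1) again, $\int(f_n)_+$ is bounded, so we may assume $\ell_n\to\ell$ and $f_n\to f$. Testing the equation with $(|X_n|^2-1-|\ell_n|)_+X_n$ gives $|X_n|^2\le1+|\ell_n|$. The weak limit $X=(x,y)$ thus satisfies $f\le|X|^2\le1+|\ell|$.

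Let $\chi$ be a cutoff supported where (A.1) holds. Let $Y$ be admissible for $t_n$, with $|Y|^2\ge f_n$ on $\operatorname{supp}\chi$, and put $D=X_n-Y$. Where $U_n>0$, we have $2\langle X_n,D\rangle\le|D|^2-2\varepsilon_nU_n$. Testing the equation with $\chi^2D$ and using (A.1) gives
$$\int|\nabla(\chi D)|^2+2\varepsilon_n\int\chi^2U_n^2\le2\int|\nabla\chi|^2|D|^2-2\int\langle\nabla Y,\nabla(\chi^2D)\rangle.\tag{A.2}$$

We may append zero components to $x_n$. Let $\gamma$ be a logarithmic cutoff that equals $\pi/2$ near the limits of the corners and has small $H^1$ norm. Take
$$Y=\big(x,\ |y|\sin\gamma,\ \|f_n-f\|_\infty^{1/2};\ y\cos\gamma\big).$$
Let $n\to\infty$ in (A.2), and then let $\gamma\to0$. We obtain
$$X_n\to X\text{ strongly in }H^1,\qquad\varepsilon_n\int U_n^2\to0.\tag{A.3}$$

### A.3. The limit is an extremal disk

Let $v'$ denote the derivative of the angular velocity of $v$ along $\partial\mathbb D$. In (6.2), choose $v$ with $v'=1$ near the limits of the corners. This shows that the numbers $s_j\delta_n$ are bounded. Call their limits $\sigma_j\geq0$. Then
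$$-8\operatorname{Re}\int\mathfrak h\,v_{\bar z}+\int\langle\ell,v\rangle\,d\mathfrak m+\sum\sigma_jv'(t_j)=0$$
for all $v$, where the $t_j$ are the limits of the corners.

Fields with shrinking support, bounded gradient and $v'(t_j)=1$ show that all $\sigma_j$ vanish. The holomorphic field $v=\ell-\bar\ell z^2$ then gives $\int(|\ell|^2-\operatorname{Re}(\bar\ell^2z^2))\,d\mathfrak m=0$. As $\mathfrak m$ has no atoms, $\ell=0$, and hence $|X|=1$. Finally, $v_{\bar z}$ can be any smooth function, so $\mathfrak h=0$.

The inequalities $\mu\ge1$ and $\nu\ge1$ pass to the limit, because points have zero capacity. In particular, neither $A$ nor $B$ disappears, since a constant map would otherwise contradict $\nu\geq1$. Deleting the collapsed arcs, we obtain a polygon $t'$ with at least two corners.

The conservation law $\operatorname{div}(X_n\wedge\nabla X_n)=0$ passes to the limit on $M_{t'}$ minus finitely many points, and so on all of $M_{t'}$. Thus $X$ is weakly harmonic, and it is smooth by Hélein's theorem [Hél]. The identity $U_n|X_n|^2=|\nabla X_n|^2-\frac12\Delta|X_n|^2$, together with (6.1) and (A.3), gives $\mathfrak m=|\nabla X|^2$.

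Since $X$ is conformal and non-constant, $y\not\equiv0$. So $X$ is an extremal disk on $t'$, with energy $\Lambda$.

### A.4. No arc collapses

Suppose that the length $d_n\ge\delta_n$ of the shortest arc tends to zero. Let $z_n$ be one of its endpoints. Put
$$F_n(\rho)=\int_{B_\rho(z_n)\cap\mathbb D}|\nabla X_n|^2+2\varepsilon_nU_n^2,\qquad K_n=\max_{\rho\ge d_n}\rho^{-3/2}F_n(\rho).$$
Let the maximum be attained at $\rho_n$, and set $\tau_n=F_n(\rho_n)^{1/2}$.

The ball of radius $d_n$ contains portions of both $A$ and $B$ of length comparable to $d_n$. Poincaré's inequality on that ball, and then on dyadic balls, gives
$$\operatorname*{mean}_{B_\rho(z_n)\cap\mathbb D}|y_n|^2\le CK_n\rho^{3/2}\qquad(d_n\le\rho\le1).\tag{A.4}$$
By Lemma 2.1(2), $K_n\to\infty$. Hence $\rho_n\to0$ and $\rho_n=o(\tau_n)$. By (A.3), $\tau_n\to0$.

We now use the half-plane coordinate $\zeta=-i\rho_n^{-1}\log(z/z_n)$, with half-disks $B_R^+$. Let $c_n$ be the mean of $x_n$ over $B_1^+$. The maps $(x_n-c_n,y_n)/\tau_n$ converge weakly in $H^1_{\rm loc}$ to a map $(x_*,y_*)$. Its energy on $B_R^+$ is at most $R^{3/2}$ for $R\ge1$.

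Put $g_n=(|X_n|^2-f_n)/\tau_n$. Its gradient is bounded in $L^2_{\rm loc}$. Its negative part is at most $2\varepsilon_nU_n/\tau_n$. This tends to zero in $L^2_{\rm loc}$, because $\varepsilon_n/\rho_n^2\to0$. It follows that
$$|c_n|^2\ge f_n-o(\tau_n)\quad\text{on each }B_R^+.\tag{A.5}$$
Moreover, $c_n$ tends to a unit vector $e$, and $\nabla g_n\rightharpoonup2\nabla\langle e,x_*\rangle$.

*The $x$-part disappears.* Divide the conservation laws by $\tau_n$ and pass to the limit. This shows that $e\wedge x_*$ and $y_*$ are harmonic, with their natural boundary conditions. For a bounded, compactly supported $\phi\in H^1$, the identity for $\Delta|X_n|^2$ gives
$$\int\langle\nabla g_n,\nabla\phi\rangle=\frac2{\tau_n}\int\phi\,U_n|X_n|^2+o(1).\tag{A.6}$$
So $\langle e,x_*\rangle$, reflected evenly, is superharmonic on the plane. Also, the mass of $U_n$ on each $B_R^+$ is $O(\tau_n)$.

Let $\bar g_n$ be the mean of $g_n$ over $B_1^+$. There are two cases.

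- If $\bar g_n$ is bounded, then $\langle e,x_*\rangle$ is bounded below, hence constant.
- If $\bar g_n\to\infty$, use the test function $\phi\min(1,2(g_n)_+/\bar g_n)$ in (A.6). It vanishes where $U_n>0$, and it converges boundedly to $\phi$ in $H^1$. So $\langle e,x_*\rangle$ is harmonic.

In both cases $x_*$ is harmonic on the plane, with subquadratic energy growth and zero mean on $B_1^+$. Thus $x_*=0$.

*The convergence is strong.* By (A.5), there is $c_n'=(1+o(\tau_n))c_n$ with $|c_n'|^2\ge f_n$ on $B_R^+$. Apply (A.2) to $Y=(c_n',\tau_n\hat y)$, where $\hat y$ approximates $y_*$ in $H^1$ and vanishes near the limits of the rescaled corners. Divide by $\tau_n^2$.

We find that the rescaled maps converge strongly in $H^1_{\rm loc}$, and that $\varepsilon_n\int U_n^2=o(\tau_n^2)$ over each $B_R^+$. In particular, $\int_{B_1^+}|\nabla y_*|^2=1$.

*Conclusion.* If $d_n/\rho_n\to0$, then (A.4) gives a mean of $|y_*|^2$ at most $CR^{3/2}$ on every $B_R^+$. This contradicts Lemma 2.1(2). So $d_n/\rho_n$ is bounded below. The rescaled corners that stay bounded therefore converge to distinct points $t_j^*$, and there are at least two of them. Thus Lemma A.1 applies to $y_*$, whose Hopf differential is $\mathfrak h_*=\sum r_j/(\zeta-t_j^*)$.

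For compactly supported $v$ that is real on the boundary, reflection and the Cauchy–Pompeiu formula give
$$-8\operatorname{Re}\int\mathfrak h_*v_{\bar\zeta}=4\pi\sum r_jv(t_j^*).$$
Let $\chi$ be a cutoff equal to $1$ on a large half-disk containing all the $t_j^*$. Apply (6.2) to the fields that read $v=\chi$ and $v=\chi\zeta$ in the coordinate $\zeta$, and divide by $\tau_n^2$.

The second term tends to zero. The third is $O(\rho_n/\tau_n)$, so it also tends to zero. The last term is zero for the first field and non-negative for the second. Hence
$$\sum r_j=0,\qquad\sum r_jt_j^*\le0,$$
which contradicts Lemma A.1. So no arc collapses, and $t'$ has $2b$ corners. ∎
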